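\documentclass[12pt]{amsproc}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rk}{Remark}[section]

\newcommand{\ee}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\rr}{\mathbb R}
\newcommand{\LL}{\mathbb L^2}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\KK}{\mathcal K}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dg}{\mathrm{diag}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Minimal Surfaces with White-Fractional Noise]
{Scaling Limits and Critical Roughness of Minimal Surfaces with White-Fractional Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60H15, 60H35, 60K37, 82B44}
\keywords{minimal surface in a random environment, KPZ equation, fractional Brownian field, Wong-Zakai approximation, Galerkin approximation, log-concavity}

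\begin{abstract}
We study elastic surfaces of dimension $d$ and arbitrary codimension in a Gaussian potential which is white along the surface and fractional, with any Hurst index $H\in(0,1)$, in the height. We first control the effect of a Wong-Zakai regularization on the centered minimal energy by the It\^o isometry alone. We then control the Galerkin error of the regularized problem by a Hilbert-Schmidt norm. For $d\le3$ these estimates show that the surface and its centered energy have a unique, universal scaling limit. For $d=4$ they lead to the conjectured order $(\log m)^{1/(4-2H)}$ of the typical height in a box of side $m$. They also give the inviscid and large-scale limits of the KPZ equation with this noise in every space dimension.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec1}

This paper concerns the minimizer $\varphi^m$ of the random energy
\begin{align}\label{lat}
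E_m(\varphi)=\frac12\sum_{v\sim w}|\varphi_v-\varphi_w|^2+\sum_{v\in Q_m}\eta_v(\varphi_v)
\end{align}
among all $\varphi:\mathbb Z^d\to\rr^n$ which vanish outside $Q_m=\{1,\dots,m-1\}^d$. The first sum runs over the edges of $\mathbb Z^d$. The $\eta_v$ are independent fractional Brownian fields with Hurst index $H\in(0,1)$, that is, centered Gaussian fields with $\eta_v(0)=0$ and
\begin{align}\label{fbm}
\ee|\eta_v(y)-\eta_v(y')|^2=|y-y'|^{2H},\quad y,y'\in\rr^n.
\end{align}
For $n=1$ and $H=1/2$ this is the standard model of a domain wall in the $(d+1)$-dimensional random field Ising model \cite{GM82}. The two terms in \eqref{lat} balance at height $m^\zeta$ and energy $m^\chi$, where
\begin{align}\label{exp}
\zeta=\frac{4-d}{4-2H},\qquad \chi=2\zeta+d-2=H\zeta+\frac d2.
\end{align}

Rigorous results on \eqref{lat} are recent. Building on \cite{DEHP24}, Dembin, Elboim and Peled \cite{DEP25} proved for $d\le3$ that the height of $\varphi^m$ has order $m^\zeta$ and that $E_m(\varphi^m)$ has fluctuations of order $m^\chi$. For $d=n=1$ and $H=1/2$, Otto, Palmieri and Wagner \cite{OPW25} proved tightness of the rescaled minimizers and found the leading term of the energy, which has order $m\log m$; see \cite{OP26} for a quantitative version.

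These works leave two problems open. The first is whether the rescaled surface and the centered energy converge when $d\le3$. The second concerns the critical dimension $d=4$. There the typical height is predicted to have order $(\log m)^{1/(4-2H)}$, by Emig and Nattermann \cite{EN98} for the Brownian case and in \cite{DEP25} in general. The lower and upper bounds proved in \cite{DEP25} are $(\log\log m)^{1/(4-2H)}$ and $(\log m)^{5/(4-2H)}$. We solve both problems, for all $H$ and $n$.

Our plan is the one used by Cao, Hong and Liu \cite{CHL17} for stochastic heat and wave equations with white-fractional noise. One averages the noise over cells of size $h$ and measures the error of this Wong-Zakai approximation by the It\^o isometry, which gives $h^H$ with no loss. One then applies a Galerkin method to the regularized problem, at the price of a negative power of $h$, and balances the two errors. In \cite{CHL17} the error passes from the noise to the solution by Gronwall's inequality. This step is not available for the nonconvex problem \eqref{lat}, whose rescaled minimum may even diverge. We replace it by the following observation: \emph{the noise seen from the surface has a log-concave density with respect to its original Gaussian law} (see Theorem \ref{logc}). Selecting the surface can therefore shift the mean of an error term, but the Gaussian bounds on its fluctuations remain valid.

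The main results are as follows. Let $d\le3$, and let $F^{h,N}$ be the minimal energy of the continuum problem on $(0,1)^d$ with the noise regularized at scale $h$ and with $N^d$ Fourier modes per component. There is a random variable $\EE$ such that, for all $p\ge2$ (see Theorem \ref{rate}),
\begin{align}\label{main1}
\big\|F^{h,N}-\ee F^{h,N}-\EE\big\|_{L^p(\Omega)}
\le C\Big(h^H+h^{2H-2}N^{-\frac{4-d}2}\Big).
\end{align}
There is also a continuous random surface $u_\infty$ such that (see Theorem \ref{limit})
\begin{align}\label{main2}
\bigg(\frac{E_m(\varphi^m)-\ee E_m(\varphi^m)}{m^\chi},\ \frac{\varphi^m(m\,\cdot)}{m^\zeta}\bigg)\longrightarrow(\EE,u_\infty)
\end{align}
in law in $\rr\times C([0,1]^d;\rr^n)$. The limit is the same at every positive temperature, and it does not depend on the short-distance form of \eqref{fbm}. For $d=4$ we prove (see Theorem \ref{crit})
\begin{align}\label{main3}
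\frac1{m^4}\sum_{v\in Q_m}\ee|\varphi^m_v|^{2H}\asymp\frac{\Var E_m(\varphi^m)}{m^4}\asymp(\log m)^{\frac{2H}{4-2H}},
\end{align}
where $\asymp$ means equality up to constant factors.

When $d=1$, \eqref{lat} is the discrete action of the KPZ equation
\begin{align}\label{kpz}
\partial_t\Psi+\tfrac12|\nabla\Psi|^2=\tfrac\nu2\Delta\Psi+\partial_tW,\quad (t,y)\in\rr_+\times\rr^n,
\end{align}
with $W$ Brownian in $t$ and fractional in $y$. Its exponents were predicted in \cite{MHKZ89}. For $n=1$, $\partial_y\Psi$ solves the Burgers equation forced by the noise of \cite{CHL17}. Inviscid limits were obtained in \cite{BL18,EKMS00} for spatially smooth forcing. We show that after centering, \eqref{kpz} has a limit as $\nu\to0$ for all $H$ and $n$, and that this limit is a universal large-scale fixed point (see Theorem \ref{fix}).

Section \ref{sec2} sets up the continuum problem and proves the log-concavity. Sections \ref{sec3} and \ref{sec4} treat the Wong-Zakai and Galerkin approximations and lead to \eqref{main1}. Section \ref{sec5} contains \eqref{main2}, \eqref{main3} and the results on \eqref{kpz}. Positive constants $c,C$ may change from line to line and do not depend on the discretization parameters.

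\section{The random energy and its log-concavity}
\label{sec2}

In this section, we realize all the potentials to be compared as integrals of one white noise. We then describe this noise from the point of view of the surface.

\subsection{Stochastic integrals along surfaces}

Let $\OO=(0,1)^d$ and $\LL=L^2(\OO;\rr^n)$, with inner product $(\cdot,\cdot)$. We regard $\HH=L^2(\OO\times\rr^n;\mathbb C)$, with variables $(x,q)$, as a real Hilbert space, and let $\xi$ be an isonormal Gaussian process on $\HH$. We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, always with $2\le p<\infty$, and $\bar X=X-\ee X$.

An \emph{amplitude} is a measurable function $a:\OO\times\rr^n\to\mathbb C$ such that $|a(x,q)|\le a^*(q)$, where
\begin{align}\label{amp}
\int_{\rr^n}\min(|q|^2,|q|^\alpha)\,a^*(q)^2dq<\infty\quad\text{for some }\alpha\in(0,2).
\end{align}
It is \emph{homogeneous} if it is real and independent of $x$. For $u\in\LL$ define
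\begin{align*}
W_a(u)=\xi\big(a\,(e^{iq\cdot u}-1)\big),
\end{align*}
where $e^{iq\cdot u}$ stands for $e^{iq\cdot u(x)}$. The It\^o isometry reads
\begin{align}\label{ito}
\|W_a(u)-W_a(u')\|_2^2=\big\|a\,(e^{iq\cdot(u-u')}-1)\big\|_\HH^2,
\end{align}
and this is at most $C(\|u-u'\|_{\LL}^\alpha+\|u-u'\|_{\LL}^2)$. The white-fractional potential corresponds to $a_H(q)=c_{n,H}|q|^{-n/2-H}$, with $c_{n,H}$ chosen so that \eqref{ito} equals $\int_\OO|u-u'|^{2H}dx$.

For $\psi\in\LL$, multiplication by $e^{iq\cdot\psi}$ is an isometry of $\HH$. Replacing $\xi(g)$ by $\xi(e^{iq\cdot\psi}g)$ thus defines a law-preserving operator $U_\psi$ on $\xi$-measurable random variables, and
\begin{align}\label{shift}
U_\psi W_a(u)=W_{ae^{iq\cdot\psi}}(u)=W_a(u+\psi)-W_a(\psi).
\end{align}
For $X\in L^2(\Omega)$ the map $\psi\mapsto U_\psi X$ is continuous from $\LL$ to $L^2(\Omega)$, by approximation with bounded continuous cylindrical functions.

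Let $\CC$ be the separable Banach space of continuous functions $X$ on $\rr^D$ with $X(z)=o(|z|^{3/2})$ at infinity, normed by $\sup_z|X(z)|/(1+|z|^{3/2})$. For $X\in\CC$ and $\nu>0$ set
\begin{align*}
M_\nu(X)&=-\nu\log\int_{\rr^D}e^{-(|z|^2/2+X(z))/\nu}\frac{dz}{(2\pi\nu)^{D/2}},\\
M_0(X)&=\min_z\big\{\tfrac12|z|^2+X(z)\big\}.
\end{align*}
The next lemma is only used with the dimension $D$ fixed.

\begin{lm}\label{lap}
{\rm(i).} The map $(\nu,X)\mapsto M_\nu(X)$ is continuous on $[0,\infty)\times\CC$, and $|M_\nu(X)|\le C(1+D\nu+\|X\|_\CC^4)$.

{\rm(ii).} Let $X_j$ be random fields such that, for some $\beta\in(0,1]$ and all $p$,
\begin{align*}
\|X_j(0)\|_p\le C_p,\qquad\|X_j(z)-X_j(z')\|_p\le C_p\big(|z-z'|^\beta+|z-z'|\big).
\end{align*}
Then they have versions which are bounded in every $L^p(\Omega;\CC)$. If $X_j(z)$ converges in probability for each $z$, then $X_j$ converges in every $L^p(\Omega;\CC)$.
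\end{lm}

\begin{proof}
(i). Young's inequality gives $|X(z)|\le|z|^2/4+C(1+\|X\|_\CC^4)$. This implies the bound. It also gives the continuity, by dominated convergence if $\nu>0$ and by Laplace's method at $\nu=0$.

(ii). By Kolmogorov's criterion, the $C^{\beta/2}$-norm of $X_j$ on the unit cube at $l\in\mathbb Z^D$ has $L^p$-norm at most $C_p(1+|l|)$. Both claims follow, since $\sum_l(1+|l|)^{-p/2}<\infty$ for $p>2D$.
\end{proof}

A \emph{Galerkin operator} is an operator $G=BB^*$ on $\LL$, where $B:\rr^D\to\LL$ is linear and injective and its range consists of bounded functions. For $\nu\ge0$ define
\begin{align*}
F_\nu(a,G)=M_\nu(W_a\circ B).
\end{align*}
This depends on $B$ only through $G$, and it has all moments by Lemma \ref{lap}. In particular, $F_0(a,G)$ is the minimum of $\frac12(G^{-1}u,u)+W_a(u)$ over the range of $G$, and $F_\nu(a,0)=0$.

The associated \emph{surface} is $u=Bz$. For $\nu=0$, $z$ is a measurably chosen minimizer. For $\nu>0$, $z$ is sampled, given $\xi$, from the Gibbs density proportional to $e^{-(|z|^2/2+W_a(Bz))/\nu}$. The expectation $\ee$ includes this sampling, and $\langle\cdot\rangle=\ee[\,\cdot\,|\,\xi]$.

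\subsection{The noise seen from the surface}

For $g\in\HH$, let $\xi^u(g)$ be the value at the random point $z$ of a jointly measurable version of the Gaussian field $z\mapsto\xi(e^{iq\cdot Bz}g)$.

\begin{tm}\label{logc}
Let $\nu>0$, let $g_1,\dots,g_r$ be orthonormal in $\HH$, and put $X=(\xi^u(g_l))_{l\le r}$. Then $(z,X)$ has a density $\rho(z,y)e^{-|y|^2/2}$ on $\rr^D\times\rr^r$ with $\rho$ log-concave.
\end{tm}

\begin{proof}
For $(z,\omega)\in\rr^D\times\CC$ define
\begin{align*}
V(z,\omega)=\log\int_{\rr^D}\exp\Big(-\frac{z\cdot w+|w|^2/2+\omega(w)}\nu\Big)dw.
\end{align*}
The exponent is affine in $(z,\omega)$, so the continuous function $V$ is jointly convex by H\"older's inequality. By \eqref{shift}, the Gibbs density at a fixed point $z$ equals $\exp(-V(z,U_{Bz}(W_a\circ B)))$. Also $\xi(e^{iq\cdot Bz}g_l)=U_{Bz}\xi(g_l)$. Since $U_{Bz}$ preserves laws, Fubini's theorem gives, for $\Phi\ge0$,
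\begin{align*}
\ee\,\Phi(z,X)=\int_{\rr^D}\ee\Big[\Phi\big(z,(\xi(g_l))_{l\le r}\big)\,e^{-V(z,W_a\circ B)}\Big]dz.
\end{align*}

Complete $(g_l)$ to an orthonormal basis of $\HH$ and put $\omega_l=\ee[\xi(g_l)W_a\circ B]\in\CC$. By martingale convergence, $W_a\circ B=\sum_l\xi(g_l)\omega_l$ a.s. in $\CC$. Hence the density has the stated form, with
\begin{align*}
\rho(z,y)=(2\pi)^{-\frac r2}\,\ee\exp\Big(-V\Big(z,\sum_{l\le r}y_l\omega_l+\sum_{l>r}\xi(g_l)\omega_l\Big)\Big).
\end{align*}
Let $\rho_J$ be the same expression with the last sum restricted to $r<l\le J$. Marginals of log-concave functions are log-concave by Pr\'ekopa's theorem \cite{Pre73}, so $\rho_J$ is log-concave.

It remains to show that $\rho_J\to\rho$ pointwise. Fix $(z,y)$ and put $\omega=\sum_{l\le r}y_l\omega_l$. Let $\mu$ be the probability measure proportional to the integrand in $V(z,\omega)$. Jensen's inequality gives
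\begin{align*}
e^{-V(z,\omega+\omega')}\le e^{-V(z,\omega)}\exp\Big(\frac1\nu\int\omega'd\mu\Big).
\end{align*}
For $\omega'=\sum_{r<l\le J}\xi(g_l)\omega_l$, the last integral is a centered Gaussian variable whose variance is bounded in $J$. The variables in the definition of $\rho_J$ are therefore uniformly integrable, and the convergence follows.
\end{proof}

A probability measure with a log-concave density relative to the standard Gaussian measure satisfies the logarithmic Sobolev inequality with the Gaussian constant \cite{BL00}. By \cite{AS94} it then satisfies $\|\Phi-\ee\Phi\|_p\le\sqrt p\,\||\nabla\Phi|\|_p$. Taking marginals in Theorem \ref{logc} and making a linear change of variables, we obtain the form used below.

\begin{cor}\label{poi}
Let $\nu>0$. The law of $u$ is log-concave. If $g_1,\dots,g_r\in\HH$ have Gram matrix at most $\sigma^2I$ and $X=(\xi^u(g_l))_{l\le r}$, then every polynomial $\Phi$ satisfies
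\begin{align*}
\|\Phi(X)-\ee\Phi(X)\|_p\le\sigma\sqrt p\,\big\||\nabla\Phi(X)|\big\|_p.
\end{align*}
\end{cor}

\section{Wong-Zakai approximations}
\label{sec3}

In this section, we regularize the potential in the height variable and estimate the resulting error, uniformly in $G$ and $\nu$.

We average over cells of size $h>0$ as in \cite{CHL17}, but we let the cell move with the surface in order to keep the symmetry \eqref{shift}:
\begin{align*}
\frac1{h^n}\int_{[-\frac h2,\frac h2]^n}\big(W_{a_H}(u+y)-W_{a_H}(y)\big)dy=W_{a^h}(u),
\end{align*}
where
\begin{align*}
a^h(q)=a_H(q)\prod_{l=1}^n\frac{\sin(hq_l/2)}{hq_l/2}.
\end{align*}
For a homogeneous amplitude put $\sigma_l(a)=\||q|^la\|_\HH$, $l=1,2$. The product above is $1+O(|hq|^2)$ near the origin and $O(|hq|^{-1})$ at infinity. Thus, by scaling, for all $h>0$,
\begin{align}\label{wz}
\|a_H-a^h\|_\HH=Ch^H,\qquad\sigma_1(a^h)=Ch^{H-1}.
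\end{align}

\begin{tm}\label{con}
Let $a,b$ be amplitudes with $a-b\in\HH$. For every Galerkin operator $G$ and every $\nu\ge0$,
\begin{align*}
\|\bar F_\nu(a,G)-\bar F_\nu(b,G)\|_p\le2\sqrt p\,\|a-b\|_\HH.
\end{align*}
In particular, $\|\bar F_\nu(a_H,G)-\bar F_\nu(a^h,G)\|_p\le C\sqrt p\,h^H$ with $C=C(n,H)$.
\end{tm}

\begin{proof}
By Lemma \ref{lap} we may assume $\nu>0$. Put $g=a-b$, and let $u$ be the surface for the amplitude $b+\theta g$. Then
\begin{align*}
\frac d{d\theta}F_\nu(b+\theta g,G)=\langle W_g(u)\rangle=\langle\xi^u(g)\rangle-\xi(g).
\end{align*}
By Jensen's inequality and Corollary \ref{poi}, the first term has centered $L^p$-norm at most $\sqrt p\,\|g\|_\HH$. So does the Gaussian variable $\xi(g)$. We conclude by integrating over $\theta\in[0,1]$. Centering commutes with this integral, because by concavity in $\theta$ the derivative is dominated by the increments over $[-1,0]$ and $[1,2]$.
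\end{proof}

We next pass from the energy to the surface. For $f\in\LL$ define
\begin{align*}
\Lambda(f)=F_\nu(a,G)-M_\nu\big(W_a\circ B-(f,B\,\cdot)\big).
\end{align*}
This function is convex and vanishes at $0$. Completing the square and using \eqref{shift}, we get
\begin{align}\label{tilt}
\Lambda(f)=(1-U_{Gf})\bar F_\nu(a,G)-W_a(Gf)+\tfrac12(f,Gf).
\end{align}
This is the statistical tilt symmetry of \cite{SVBO88}. The idea of combining it with concentration to bound heights is taken from \cite{DEHP24,DEP25}.

\begin{lm}\label{sur}
For $\nu\ge0$, $f\in\LL$ and $s>0$,
\begin{align}
\|(f,u)\|_p&\le2p\nu+(f,Gf)+6\sqrt p\,\|W_a(Gf)\|_2,\label{sur1}\\
\ee\big|(f,u)-s^{-1}\Lambda(sf)\big|&\le\tfrac s2(f,Gf)+2\nu/s.\label{sur2}
\end{align}
For $\nu=0$ the minimizer is a.s. unique and its law is log-concave.
\end{lm}

\begin{proof}
Put $Y(f)=(f,u)-\Lambda(f)$. We have $\langle e^{Y(f)/\nu}\rangle=1$ if $\nu>0$, and $Y(f)\le0$ if $\nu=0$. In both cases
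\begin{align*}
\ee Y(f)\le0,\qquad\ee Y(f)_+\le\nu,\qquad\|Y(f)_+\|_p\le p\nu.
\end{align*}
By \eqref{tilt} and Theorem \ref{con} with $b=ae^{iq\cdot Gf}$,
\begin{align*}
\ee\Lambda(f)=\tfrac12(f,Gf),\qquad\|\bar\Lambda(f)\|_p\le3\sqrt p\,\|W_a(Gf)\|_2.
\end{align*}
Since $|(f,u)|\le\sum_\pm(Y(\pm f)_++|\Lambda(\pm f)|)$, we obtain \eqref{sur1}. Letting $s\to0$ in $s^{-1}\ee Y(\pm sf)\le0$ gives $\ee(f,u)=0$. Then \eqref{sur2} follows from $|Y|=2Y_+-Y$.

For $\nu=0$, \eqref{sur2} shows that all measurable choices of $u$ agree a.s. This applies to the lexicographically smallest and largest minimizers, so the minimizer is unique. The Gibbs measures therefore converge to it as $\nu\to0$, and log-concavity is preserved under weak limits \cite{Bor74}.
\end{proof}

\section{Galerkin approximations for regularized energies}
\label{sec4}

In this section, we compare two discretizations of a regularized problem and then remove both cutoffs. For a symmetric operator $G=\sum_j\mu_jv_j\otimes v_j$ of finite rank, let $\|G\|_\dg$ be the $L^2(\OO)$-norm of the matrix function $\sum_j\mu_jv_j(x)v_j(x)^{\mathsf T}$. The Hilbert-Schmidt norm is denoted by $\|\cdot\|_\HS$.

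\begin{tm}\label{gal}
Let $a$ be a homogeneous amplitude with compact support. For all Galerkin operators $G_0,G_1$ and all $\nu\ge0$,
\begin{align*}
\|\bar F_\nu(a,G_1)-\bar F_\nu(a,G_0)\|_p
&\le p\,\sigma_1(a)^2\|G_1-G_0\|_\HS\\
&\quad+\nu\sqrt p\,\sigma_2(a)\|G_1-G_0\|_\dg.
\end{align*}
For $\nu=0$ this holds, without the last term, for every homogeneous $a$ with $\sigma_1(a)<\infty$.
\end{tm}

\begin{proof}
Let $\nu>0$ and $G_\theta=(1-\theta)G_0+\theta G_1$. Write $G_1-G_0=\sum_{j=1}^r\mu_jv_j\otimes v_j$, where $(v_j)$ is an orthonormal basis of the sum of the ranges of $G_0$ and $G_1$. On this space $W_a$ is smooth, and its derivatives belong to $\CC$ by Lemma \ref{lap}. At the surface $u$ associated with $G_\theta$ they satisfy
\begin{align*}
X_j&:=\partial_{v_j}W_a(u)=\xi^u(g_j),& g_j&=i(q\cdot v_j)a,\\
X_0&:=\sum_j\mu_j\partial_{v_j}^2W_a(u)=\xi^u(g_0),& g_0&=-\sum_j\mu_j(q\cdot v_j)^2a.
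\end{align*}
Now $e^{-F_\nu(a,G_\theta)/\nu}$ is the integral of $e^{-W_a/\nu}$ against the centered Gaussian measure with covariance $\nu G_\theta$. Differentiating in the covariance gives
\begin{align}\label{der}
\frac d{d\theta}F_\nu(a,G_\theta)=\frac\nu2\langle X_0\rangle-\frac12\Big\langle\sum_{j=1}^r\mu_jX_j^2\Big\rangle.
\end{align}
By \eqref{sur1}, the right-hand side is bounded in $L^1(\Omega)$ uniformly in $\theta\in(0,1)$.

Corollary \ref{poi} gives $\|\bar X_0\|_p\le\sqrt p\,\sigma_2(a)\|G_1-G_0\|_\dg$. For the quadratic term, note that complex conjugation is an isometry of $\HH$. As $a$ is real, it turns the field $W_a(\cdot)$ into $W_a(-\,\cdot)$. This changes $X_j$ into $-X_j$, so $\ee X_j=0$ for $j\ge1$. The Gram matrix of $g_1,\dots,g_r$ is at most $\sigma_1(a)^2I$. Using Corollary \ref{poi} twice, with Minkowski's inequality in between, we find
\begin{align*}
\Big\|\frac12\sum_j\mu_j\big(X_j^2-\ee X_j^2\big)\Big\|_p
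&\le\sigma_1(a)\sqrt p\,\Big(\sum_j\mu_j^2\|X_j\|_p^2\Big)^{\frac12}\\
&\le p\,\sigma_1(a)^2\|G_1-G_0\|_\HS.
\end{align*}
Centering and integrating \eqref{der} proves the claim for $\nu>0$, and Lemma \ref{lap} extends it to $\nu=0$. The last statement follows by truncating $a$ and applying Theorem \ref{con}.
\end{proof}

\begin{rk}
For a linear potential $W(u)=(X,u)$, which is Larkin's model \cite{Lar70}, the minimal energy is $-\frac12(X,GX)$. Theorem \ref{gal} says that the error bound of this explicit model remains valid for the nonconvex problem.
\end{rk}

We can now define the centered energy of the continuum problem.

\begin{tm}\label{wel}
Let $a$ be a homogeneous amplitude and $G$ a nonnegative symmetric Hilbert-Schmidt operator on $\LL$. There is a centered $\xi$-measurable random variable $\EE(a,G)$ with the following property. If homogeneous amplitudes $a_j$, Galerkin operators $G_j$ and numbers $\nu_j\ge0$ satisfy
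\begin{align*}
\|\min(1,|q|)(a_j-a)\|_\HH+\|G_j-G\|_\HS+\nu_j\big(1+\|G_j\|_\dg\big)\to0,
\end{align*}
then $\bar F_{\nu_j}(a_j,G_j)\to\EE(a,G)$ in every $L^p(\Omega)$.
\end{tm}

\begin{proof}
Fix $R\ge1$ and a Galerkin operator $G'$, and put $b_j=a_j1_{\{|q|\le R\}}$ and $b=a1_{\{|q|\le R\}}$. Then $\sigma_l(b_j-b)\to0$ for $l=1,2$, so $\bar F_{\nu_j}(b_j,G')\to\bar F_0(b,G')$ in $L^p$ by Lemma \ref{lap}. We replace $a_j$ by $b_j$ using Theorem \ref{con}, and then $G_j$ by $G'$ using Theorem \ref{gal}. This gives
\begin{align*}
\limsup_{j\to\infty}\|\bar F_{\nu_j}(a_j,G_j)-\bar F_0(b,G')\|_p
\le2\sqrt p\,\|a-b\|_\HH+p\,\sigma_1(b)^2\|G-G'\|_\HS.
\end{align*}
Since $G$ is a Hilbert-Schmidt limit of Galerkin operators, the right-hand side can be made arbitrarily small by choosing first $R$ and then $G'$. Thus the sequence is Cauchy. Interlacing two sequences shows that the limit depends only on $a$ and $G$.
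\end{proof}

Let $G_\Delta$ be the inverse of the Dirichlet operator $-\Delta$ on $\OO$, acting on each component. Its eigenfunctions are $e_j(x)=2^{d/2}\prod_l\sin(\pi j_lx_l)$ with eigenvalues $(\pi|j|)^{-2}$, $j\in\mathbb N_+^d$. It is Hilbert-Schmidt exactly when $d\le3$. Let $G_{\Delta,N}$ be its restriction to the modes $j\in\{1,\dots,N\}^d$. In the notation of \eqref{main1}, $\EE=\EE(a_H,G_\Delta)$ and $F^{h,N}=F_0(a^h,G_{\Delta,N})$.

\begin{tm}\label{rate}
There is $C=C(n,H)$ such that, for $G$ as in Theorem \ref{wel}, every Galerkin operator $G'$ and all $h>0$,
\begin{align}
\|\EE(a_H,G)-\bar F_0(a^h,G')\|_p&\le C\big(\sqrt p\,h^H+p\,h^{2H-2}\|G-G'\|_\HS\big),\label{rate1}\\
\|\EE(a_H,G)-\bar F_0(a_H,G')\|_p&\le Cp^{\frac1{2-H}}\|G-G'\|_\HS^{\frac H{2-H}}.\label{rate2}
\end{align}
In particular, \eqref{main1} holds for $d\le3$, and the choice $h=N^{-\zeta}$ gives the error $O(N^{-H\zeta})$.
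\end{tm}

\begin{proof}
Let $G_j\to G$ be Galerkin operators. By Theorems \ref{con} and \ref{gal} and by \eqref{wz}, the bound \eqref{rate1} holds with $\bar F_0(a_H,G_j)$ and $G_j$ in place of $\EE(a_H,G)$ and $G$. Let $j\to\infty$. For \eqref{rate2}, apply Theorem \ref{con} once more and minimize over $h$. Finally, $\|G_\Delta-G_{\Delta,N}\|_\HS^2\le C\sum_{|j|>N}|j|^{-4}\le CN^{d-4}$.
\end{proof}

\begin{rk}
As in \cite{CHL17}, no arbitrarily small power is lost. The exponent $H/(2-H)$ in \eqref{rate2} cannot be improved, since $F_0(a_H,\epsilon G)$ has the law of $\epsilon^{H/(2-H)}F_0(a_H,G)$. We do not prove a matching lower bound for the particular sequence $G_{\Delta,N}$.
\end{rk}

\section{Scaling limits and the critical dimension}
\label{sec5}

In this section, we apply the error estimates to \eqref{lat} and \eqref{kpz}. We allow a more general covariance than \eqref{fbm}, namely
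\begin{align}\label{gen}
\ee|\eta_v(y)-\eta_v(y')|^2=\int_{\rr^n}a(q)^2|e^{iq\cdot(y-y')}-1|^2dq,\qquad\lim_{q\to0}\frac{a(q)}{a_H(q)}=1,
\end{align}
where $a$ is a homogeneous amplitude. For $\lambda\ge1$ put $a_{[\lambda]}(q)=\lambda^{-n/2-H}a(q/\lambda)$. This rescaling leaves $a_H$ unchanged. We may take $\alpha<2H$ in \eqref{amp}. Splitting the integrals at $|q|=\epsilon\lambda$ with $\epsilon$ small, we get
\begin{gather}
\|\min(1,|q|)(a_{[\lambda]}-a_H)\|_\HH\to0\quad\text{as }\lambda\to\infty,\label{gen1}\\
\|W_{a_{[\lambda]}}(\psi)\|_2^2\le C\int_\OO\big(|\psi|^{2H}+\lambda^{\alpha-2H}|\psi|^\alpha\big)dx.\label{gen2}
\end{gather}

\subsection{Minimal surfaces in dimensions $d\le3$}

Let $k=1/m$ and $\OO_v=kv+[-k/2,k/2)^d$ for $v\in Q_m$. We identify lattice functions with functions which are constant on these cells and vanish elsewhere. Let $\Delta_k$ be the Dirichlet difference Laplacian with mesh $k$. Let $G^k$ be $(-\Delta_k)^{-1}$ on lattice functions and zero on their orthogonal complement. The samples $e_j^k$ of $e_j$, $j\in Q_m$, are orthonormal eigenfunctions of $-\Delta_k$, with eigenvalues
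\begin{align}\label{eig}
\lambda_j^k=4k^{-2}\sum_l\sin^2(\pi j_lk/2)\in\big[4|j|^2,\pi^2|j|^2\big].
\end{align}

We realize the disorder for all $m$ on one probability space by setting
\begin{align*}
\eta_v(m^\zeta y)=m^\chi W_{a_{[\lambda]}}(y1_{\OO_v}),\qquad\lambda=m^\zeta.
\end{align*}
By \eqref{exp}, these fields are independent and satisfy \eqref{gen}, and
\begin{align*}
m^{-\chi}E_m(m^\zeta u)=\tfrac12(-\Delta_ku,u)+W_{a_{[\lambda]}}(u).
\end{align*}
Fix a temperature $\vartheta\ge0$. For $\vartheta=0$, let $\mathcal F_m$ be the minimum of $E_m$ and $\varphi^m$ the minimizer. For $\vartheta>0$, let $\mathcal F_m=-\vartheta\log\int e^{-E_m(\varphi)/\vartheta}d\varphi$ and let $\varphi^m$ be a Gibbs sample. Then
\begin{align}\label{res}
m^{-\chi}\bar{\mathcal F}_m=\bar F_\nu(a_{[\lambda]},G^k),\qquad\nu=\vartheta k^\chi,
\end{align}
and $u_m=m^{-\zeta}\varphi^m$ is the associated surface. Let $\hat u_m$ be its multilinear interpolation on $\overline\OO$.

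\begin{tm}\label{limit}
Let $d\le3$, $n\ge1$ and $H\in(0,1)$. There is a continuous $\xi$-measurable surface $u_\infty$ such that, for every $a$ as in \eqref{gen}, every $\vartheta\ge0$ and every $p$,
\begin{align*}
m^{-\chi}\bar{\mathcal F}_m\to\EE(a_H,G_\Delta),\qquad\sup_{x\in\overline\OO}|\hat u_m(x)-u_\infty(x)|\to0
\end{align*}
in $L^p(\Omega)$ as $m\to\infty$.
\end{tm}

\begin{proof}
\emph{Step 1. The energy.} We have $\|e_j^k-e_j\|_{L^2}\le Ck|j|$ and $|(\lambda_j^k)^{-1}-(\pi|j|)^{-2}|\le Ck^2$. Write
\begin{align*}
e_j^k\otimes e_j^k-e_j\otimes e_j=(e_j^k-e_j)\otimes e_j^k+e_j\otimes(e_j^k-e_j).
\end{align*}
The orthonormality of the two families then gives
\begin{align*}
\|G^k-G_\Delta\|_\HS^2\le Ck^2\sum_{j\in Q_m}|j|^{-2}+Ck^{4-d}\le Ck.
\end{align*}
Moreover, $\|G^k\|_\dg\le C\sum_{j\in Q_m}|j|^{-2}\le Cm^{d/2}$, while $\chi>d/2$. The first claim follows from \eqref{gen1}, \eqref{res} and Theorem \ref{wel}.

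\emph{Step 2. Averages of the surface.} Fix $f\in\LL$, and let $\Lambda_m$ be the function \eqref{tilt} for $u_m$. We have $G^kf\to G_\Delta f$ in $\LL$. By Step 1, \eqref{gen1} and the continuity of $U_\psi$, the variable $\Lambda_m(f)$ converges in $L^2(\Omega)$ to
\begin{align*}
\Lambda_\infty(f)=(1-U_{G_\Delta f})\EE(a_H,G_\Delta)-W_{a_H}(G_\Delta f)+\tfrac12(f,G_\Delta f).
\end{align*}
Hence \eqref{sur2} gives, for every $s>0$,
\begin{align*}
\limsup_{m\to\infty}\ee\big|(f,u_m)-s^{-1}\Lambda_\infty(sf)\big|\le\tfrac s2(f,G_\Delta f).
\end{align*}
Thus $(f,u_m)$ converges in $L^1(\Omega)$ to $\lim_{s\downarrow0}s^{-1}\Lambda_\infty(sf)$. This limit is $\xi$-measurable and does not depend on $a$ or $\vartheta$.

\emph{Step 3. Equicontinuity.} Fix a grid point $x$ and $t\in(0,1]$, and put $r=\max(\sqrt t,k)$. Let $P_t=e^{t\Delta_k}$ and let $p_t(y)\ge0$ be its kernel at $(x,y)$. Then
\begin{align*}
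p_t\le Cr^{-d},\qquad(-\Delta_kp_t,p_t)\le Cr^{-d-2},\qquad\int_\OO p_t(y)e^{|y-x|/r}dy\le C.
\end{align*}
The first two bounds follow from \eqref{eig}. For the third, $p_t$ is dominated by the kernel of the free random walk. For each coordinate of its displacement, the moment generating function at $\pm1/r$ equals $\exp(2tk^{-2}(\cosh(k/r)-1))\le C$. H\"older's inequality with the weight $e^{|y-x|/r}$ now gives $\int_\OO(r^dp_t)^\beta dy\le C_\beta r^d$ for $0<\beta<2$.

Let $e$ be a unit vector, $\psi=r^{d+\zeta}p_te$ and $f=-\Delta_k\psi$. Then $(f,G^kf)\le Cr^\chi$ and $\nu\le Cr^\chi$. Since $\lambda^{-1}\le r^\zeta$, \eqref{gen2} gives $\|W_{a_{[\lambda]}}(\psi)\|_2\le Cr^{d/2+H\zeta}=Cr^\chi$. Therefore, by \eqref{sur1},
\begin{align*}
\|\Delta_kP_tu_m(x)\|_p\le Cr^{\chi-d-\zeta}=Cr^{\zeta-2}\le Ct^{\zeta/2-1}.
\end{align*}
Integration in $t$ yields $\|u_m(x)-P_tu_m(x)\|_p\le Ct^{\zeta/2}$. As $P_1$ has norm at most $e^{-4}$ on $\LL$, the case $t=1$ shows that $u_m$ is bounded in $L^p(\Omega;\LL)$. By the eigenfunction expansion, for grid points $x,y\in\overline\OO$,
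\begin{align*}
|P_tu_m(x)-P_tu_m(y)|\le Ct^{-5/4}|x-y|\,\|u_m\|_{\LL}.
\end{align*}
Choosing $t=\min(1,|x-y|^{1/2})$ and using $\zeta<3/2$, we obtain
\begin{align*}
\|u_m(x)-u_m(y)\|_p\le C|x-y|^{\zeta/4}.
\end{align*}
By Kolmogorov's criterion, $\hat u_m$ is bounded in $L^p(\Omega;C^{\zeta/8}(\overline\OO;\rr^n))$ for every $p$. Its averages over cubes converge in $L^1(\Omega)$ by Step 2. Hence it is Cauchy in $L^1(\Omega;C(\overline\OO;\rr^n))$, and then in every $L^p$ by interpolation.
\end{proof}

\begin{rk}
For $a=a_H$ and $\vartheta=0$, \cite[Theorem 1.2]{DEP25} bounds the tails of the rescaled centered energy and maximal height from above and below by functions of the form $C_1e^{-C_2t^{2-H}}$ and $C_1e^{-C_2t^{4-2H}}$, respectively. These bounds pass to the limit. Thus $\EE$ and $u_\infty$ are nondegenerate and not Gaussian.
\end{rk}

\subsection{Minimal surfaces in dimension $d=4$}

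We keep the notation above, with $a=a_H$ and $\vartheta=0$. Now $\zeta=0$ and $\chi=2$.

\begin{tm}\label{crit}
Let $d=4$, $m\ge2$ and $\ell_m=(\log m)^{1/(4-2H)}$. There are constants $c,C$, depending only on $n$ and $H$, such that
\begin{align}\label{crit1}
c\,\ell_m^{2H}\le\frac{\Var E_m(\varphi^m)}{m^4}\le\frac1{m^4}\sum_{v\in Q_m}\ee|\varphi_v^m|^{2H}\le C\ell_m^{2H}.
\end{align}
Moreover, $\pp(|\varphi^m_v|\ge c\,\ell_m)\ge c$ for at least $cm^4$ vertices $v$.
\end{tm}

\begin{proof}
Write $F=F_0(a_H,G^k)=m^{-2}E_m(\varphi^m)$ and $u=u_m$, and set
\begin{align*}
\Gamma^2=\sum_{j\in Q_m}(\lambda_j^k)^{-2},\qquad\tau(x)^2=\ee|u(x)|^2,\qquad J=\int_\OO\tau^{2H}dx.
\end{align*}
By \eqref{eig}, $\Gamma^2\asymp\log m$. Applying \eqref{rate2} with $G=0$ and $G'=G^k$, we get
\begin{align}\label{up}
\Var F\le C\Gamma^{\frac{2H}{2-H}}\le C\ell_m^{2H}.
\end{align}

\emph{Step 1. Energy and height.} For $X\in L^2(\Omega)$ define $\Pi X\in\HH$ by $\ee[X\xi(g)]=(\Pi X,g)_\HH$. Then $\Var X\ge\|\Pi X\|_\HH^2$. For $\nu>0$ the Malliavin derivative of $F_\nu(a_H,G^k)$ is $\langle a_H(e^{iq\cdot u}-1)\rangle$. We apply Gaussian integration by parts and the Gaussian Poincar\'e inequality, and let $\nu\to0$ with the help of Lemmas \ref{lap} and \ref{sur}. With $\phi(x,q)=\ee\,e^{iq\cdot u(x)}$, this gives
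\begin{align}\label{chaos}
\Pi F=a_H(\phi-1),\qquad\Var F\le\int_\OO\ee|u|^{2H}dx\le J.
\end{align}
The law of $u(x)$ is log-concave, so $\ee(q\cdot u(x))^4\le C(\ee(q\cdot u(x))^2)^2$ by Borell's lemma \cite{Bor74}. Expanding the cosine, we get $|1-\phi(x,q)|\ge\frac14\ee(q\cdot u(x))^2$ for $|q|\le c/\tau(x)$. The average of the right-hand side over the direction of $q$ is $|q|^2\tau(x)^2/(4n)$. Hence
\begin{align}\label{low}
\Var F\ge\|a_H(\phi-1)\|_\HH^2\ge cJ.
\end{align}
Together with \eqref{up}, this shows $J\le C\ell_m^{2H}$.

\emph{Step 2. A lower bound for $J$.} Let $\psi=G^kf$. Since $\Pi U_\psi F=e^{iq\cdot\psi}\Pi F$, the identities \eqref{tilt} and \eqref{chaos} give $\Pi\Lambda(f)=a_H\phi\,(1-e^{iq\cdot\psi})$. By convexity, $(f,u)\le s^{-1}\Lambda(sf)\le\Lambda(f)$ for $0<s\le1$. Thus \eqref{sur2} implies $s^{-1}\Lambda(sf)\to(f,u)$ in $L^2(\Omega)$, and Fatou's lemma yields
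\begin{align*}
\ee(f,u)^2\ge\|a_H\,\phi\,(q\cdot G^kf)\|_\HH^2.
\end{align*}
This is an inequality of the type found by Schwartz and Soffer \cite{SS85}. Take $f=k^{-4}1_{\OO_v}e$ with $|e|=1$, and note that $|\phi(y,q)|\ge1/2$ for $|q|\le1/\tau(y)$. With $G^k(x,y)$ the scalar kernel, we obtain for $x\in\OO_v$
\begin{align}\label{self}
\tau(x)^2\ge c\int G^k(x,y)^2\,\tau(y)^{2H-2}dy,
\end{align}
where the integral is over the union of the cells.

The function $S(x)=\int G^k(x,y)^2dy=\sum_j(\lambda_j^k)^{-2}e_j^k(x)^2$ has integral $\Gamma^2$ and is at most $16\Gamma^2$. Hence $A=\{S\ge\Gamma^2/2\}$ has measure at least $1/32$. The weighted mean
\begin{align*}
T(x)=S(x)^{-1}\int G^k(x,y)^2\,\tau(y)^{2H}dy
\end{align*}
satisfies $\int_AT\,dx\le32J$. So $T\le CJ$ on a union of cells $A'\subset A$ of measure at least $1/64$. The function $t\mapsto t^{1-1/H}$ is convex and decreasing. Jensen's inequality in \eqref{self} therefore gives
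\begin{align}\label{self2}
\tau(x)^2\ge cS(x)T(x)^{1-\frac1H}\ge c\Gamma^2J^{1-\frac1H},\quad x\in A'.
\end{align}
Raising this to the power $H$ and integrating over $A'$, we get $J^{2-H}\ge c\Gamma^{2H}$, that is, $J\ge c\,\ell_m^{2H}$.

Now \eqref{crit1} follows from \eqref{chaos} and \eqref{low}. Inserting $J\le C\ell_m^{2H}$ in \eqref{self2} gives $\tau\ge c\,\ell_m$ on $A'$. The last claim follows from Borell's lemma and the Paley-Zygmund inequality.
\end{proof}

\begin{rk}
By Markov's inequality, the expected fraction of vertices with $|\varphi_v^m|>t\ell_m$ is at most $Ct^{-2H}$. So the typical height has order $\ell_m$, which is $(\log m)^{1/3}$ for $H=1/2$ as predicted in \cite{EN98}. The energy fluctuations have order $m^2\ell_m^H$, as predicted in \cite{DEP25}. Our upper bound concerns typical vertices; we do not prove it at a prescribed vertex.
\end{rk}

\subsection{The KPZ equation}

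Let $d=1$. We take $\xi$ on $\rr\times\rr^n$ and put $W(t,y)=W_a(y1_{(0,t)})$. The results above hold with $\OO$ replaced by any interval $(s,t)$. Then $G_\Delta$ is the covariance of the Brownian bridge $\beta$ on $(s,t)$, whose expectation we denote by $\mathbf E$. For $\nu>0$ let
\begin{align*}
F_\nu^{s,t}(a)&=-\nu\log\mathbf E\,e^{-W_a(\sqrt\nu\beta)/\nu},\\
K_{\nu,a}(s,y;t,y')&=\frac{|y'-y|^2}{2(t-s)}+W_a(\gamma)+U_\gamma F_\nu^{s,t}(a),
\end{align*}
where $\gamma$ is the affine path from $(s,y)$ to $(t,y')$. As in \cite{BCJ94}, the solution of \eqref{kpz} is understood through the Cole-Hopf and Feynman-Kac formulas. By \eqref{shift} it is
\begin{align*}
\Psi_{\nu,a}(t,y')=-\nu\log\int_{\rr^n}e^{-(\Psi_0(y)+K_{\nu,a}(0,y;t,y'))/\nu}\frac{dy}{(2\pi\nu t)^{n/2}}.
\end{align*}
The rescaled function $T^{-\chi}\Psi_{\nu,a}(Tt,T^\zeta y)$ solves the same equation with viscosity $T^{-\chi}\nu$, amplitude $a_{[T^\zeta]}$ and rescaled initial data. The next theorem therefore describes the large-scale limit of \eqref{kpz}. For $a=a_H$ it also describes the inviscid limit.

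\begin{tm}\label{fix}
Let $n\ge1$ and $H\in(0,1)$, let $a$ satisfy \eqref{gen}, and let $\Psi_0$ be continuous with at most linear growth. For $s<t$ define
\begin{align*}
\KK(s,y;t,y')=\frac{|y'-y|^2}{2(t-s)}+W_{a_H}(\gamma)+U_\gamma\EE(a_H,G_\Delta).
\end{align*}
As $\nu\to0$ and $\lambda\to\infty$, for fixed times,
\begin{align*}
K_{\nu,a_{[\lambda]}}(s,y;t,y')-\ee F_\nu^{s,t}(a_{[\lambda]})&\to\KK(s,y;t,y'),\\
\Psi_{\nu,a_{[\lambda]}}(t,y')-\ee F_\nu^{0,t}(a_{[\lambda]})&\to\min_y\big\{\Psi_0(y)+\KK(0,y;t,y')\big\},
\end{align*}
locally uniformly in space and in every $L^p(\Omega)$. For $s<r<t$ there is a deterministic constant $\kappa(s,r,t)$ such that a.s., for all $y,y'$,
\begin{align*}
\KK(s,y;t,y')=\min_w\big\{\KK(s,y;r,w)+\KK(r,w;t,y')\big\}+\kappa(s,r,t).
\end{align*}
\end{tm}

\begin{proof}
For any amplitude $b$ and any $\epsilon>0$, \eqref{amp} and \eqref{ito} give $\|W_b(u)\|_2^2\le C_\epsilon+\epsilon\|u\|_{\LL}^2$. Let $\beta_N$ be the projection of $\beta$ on the first $N$ modes. By Fernique's theorem, $e^{\pm W_b(\sqrt\nu\beta_N)/\nu}$ is bounded in every $L^p$ of the product space, uniformly in $N$. Hence $F_\nu(b,G_{\Delta,N})\to F_\nu^{s,t}(b)$ in every $L^p(\Omega)$.

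Consequently Theorem \ref{con} holds for $F_\nu^{s,t}$. Also, $\|G_{\Delta,N}\|_\dg$ is bounded because $d=1$. Letting $N\to\infty$ fast enough and using \eqref{gen1} and Theorem \ref{wel}, we get $\bar F_\nu^{s,t}(a_{[\lambda]})\to\EE(a_H,G_\Delta)$ in every $L^p(\Omega)$.

The field $X(y,y')=W_{a_{[\lambda]}}(\gamma)+U_\gamma\bar F_\nu^{s,t}(a_{[\lambda]})$ thus converges at each point. By Theorem \ref{con}, its values for two affine paths $\gamma,\tilde\gamma$ differ in $L^p$ by at most $3\sqrt p\,\|W_{a_{[\lambda]}}(\gamma-\tilde\gamma)\|_2$. By \eqref{gen2} and Lemma \ref{lap}(ii), $X$ converges in $L^p(\Omega;\CC)$, which proves the first limit. The second follows from Lemma \ref{lap}(i) after the substitution $y=y'+\sqrt t\,z$.

Finally, the kernels $(2\pi\nu(t-s))^{-n/2}e^{-K/\nu}$ satisfy the Chapman-Kolmogorov equation, by the Markov property of Brownian motion. Take $-\nu\log$ of this equation and center the three kernels. By Lemma \ref{lap}(i) the integral over $w$ converges to the stated minimum. The remaining deterministic term $\ee F_\nu^{s,r}+\ee F_\nu^{r,t}-\ee F_\nu^{s,t}$ must then converge too, and $\kappa(s,r,t)$ is its limit.
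\end{proof}

\begin{rk}
(i) The Burgers velocity $\nabla\Psi_{\nu,a_H}(t)$ converges as a distribution without any centering. For $n=1$ this constructs the inviscid Burgers flow for the whole range $H\le1/2$ of noises considered in \cite{CHL17}.

(ii) The proof of Theorem \ref{logc} uses both the Gaussian law of the disorder and the quadratic form of the elastic energy. We make no claim for other disorders or other elastic energies.
\end{rk}

\begin{thebibliography}{MHKZ89}

\bibitem[AS94]{AS94} S. Aida and D. Stroock, \emph{Moment estimates derived from Poincar\'e and logarithmic Sobolev inequalities}, Math. Res. Lett. \textbf{1} (1994), 75--86.

\bibitem[BL18]{BL18} Y. Bakhtin and L. Li, \emph{Zero temperature limit for directed polymers and inviscid limit for stationary solutions of stochastic Burgers equation}, arXiv:1706.09950.

\bibitem[BCJ94]{BCJ94} L. Bertini, N. Cancrini, and G. Jona-Lasinio, \emph{The stochastic Burgers equation}, Comm. Math. Phys. \textbf{165} (1994), 211--232.

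\bibitem[BL00]{BL00} S. G. Bobkov and M. Ledoux, \emph{From Brunn-Minkowski to Brascamp-Lieb and to logarithmic Sobolev inequalities}, Geom. Funct. Anal. \textbf{10} (2000), 1028--1052.

\bibitem[Bor74]{Bor74} C. Borell, \emph{Convex measures on locally convex spaces}, Ark. Mat. \textbf{12} (1974), 239--252.

\bibitem[CHL17]{CHL17} Y. Cao, J. Hong, and Z. Liu, \emph{Approximating stochastic evolution equations with additive white and rough noises}, SIAM J. Numer. Anal. \textbf{55} (2017), 1958--1981.

\bibitem[DEHP24]{DEHP24} B. Dembin, D. Elboim, D. Hadas, and R. Peled, \emph{Minimal surfaces in random environment}, arXiv:2401.06768.

\bibitem[DEP25]{DEP25} B. Dembin, D. Elboim, and R. Peled, \emph{Minimal surfaces in strongly correlated random environments}, arXiv:2504.10379.

\bibitem[EKMS00]{EKMS00} W. E, K. Khanin, A. Mazel, and Ya. Sinai, \emph{Invariant measures for Burgers equation with stochastic forcing}, Ann. of Math. \textbf{151} (2000), 877--960.

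\bibitem[EN98]{EN98} T. Emig and T. Nattermann, \emph{Roughening transition of interfaces in disordered systems}, Phys. Rev. Lett. \textbf{81} (1998), 1469--1472.

\bibitem[GM82]{GM82} G. Grinstein and S.-K. Ma, \emph{Roughening and lower critical dimension in the random-field Ising model}, Phys. Rev. Lett. \textbf{49} (1982), 685--688.

\bibitem[Lar70]{Lar70} A. I. Larkin, \emph{Effect of inhomogeneities on the structure of the mixed state of superconductors}, Soviet Phys. JETP \textbf{31} (1970), 784--786.

\bibitem[MHKZ89]{MHKZ89} E. Medina, T. Hwa, M. Kardar, and Y.-C. Zhang, \emph{Burgers equation with correlated noise: renormalization-group analysis and applications to directed polymers and interface growth}, Phys. Rev. A \textbf{39} (1989), 3053--3075.

\bibitem[OP26]{OP26} F. Otto and M. Palmieri, \emph{Quantitative homogenization of the maximal action of curves in a Brownian potential}, arXiv:2604.27519.

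\bibitem[OPW25]{OPW25} F. Otto, M. Palmieri, and C. Wagner, \emph{On minimizing curves in a Brownian potential}, arXiv:2503.12471.

\bibitem[Pr\'e73]{Pre73} A. Pr\'ekopa, \emph{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) \textbf{34} (1973), 335--343.

\bibitem[SVBO88]{SVBO88} U. Schulz, J. Villain, E. Br\'ezin, and H. Orland, \emph{Thermal fluctuations in some random field models}, J. Stat. Phys. \textbf{51} (1988), 1--27.

\bibitem[SS85]{SS85} M. Schwartz and A. Soffer, \emph{Exact inequality for random systems: application to random fields}, Phys. Rev. Lett. \textbf{55} (1985), 2499--2501.

\end{thebibliography}
\end{document}
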